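# On the sharpness of Bass's stable range theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that $k[x_1,\dots,x_d]$ has stable rank $d+1$, for every $d$, whenever the field $k$ has dimension at least two in the sense of Kato and Kuzumaki. This includes every field of cohomological dimension at least two. Under a slightly stronger hypothesis the same holds for all generically smooth affine algebras. For a Noetherian local ring $R$ of positive dimension with finitely generated residue field, we prove that $R[x_1,\dots,x_d]$ has stable rank $\dim R+d$. For polynomial rings in at least two variables over any Noetherian ring of finite dimension, Bass's bound is sharp up to an error of two. The proofs combine reciprocity laws with iterated norm forms.

## Introduction

Let $A$ be a commutative ring. A unimodular row $(a_0,\dots,a_n)$ over $A$ is *stable* if $(a_1+c_1a_0,\dots,a_n+c_na_0)$ is unimodular for some $c_i\in A$. The *stable rank* $\operatorname{sr}(A)$ is the least $n\ge 1$ such that all unimodular rows of length $n+1$ are stable. H. Bass [1] proved that $\operatorname{sr}(A)\le\dim A+1$ for Noetherian $A$. The problem of deciding when this bound is attained, already for $k[x_1,\dots,x_d]$, was studied by L. Vaserstein and A. Suslin [15].

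Vaserstein [14] used topology to show that the bound is attained for $k\subset\mathbb R$. Suslin [13] obtained the same value from Milnor K-theory in degree $d$, in particular when the Kronecker dimension of $k$ is at least $d$. For a fixed non-real field of finite transcendence degree this covers only finitely many $d$. The general lower bound of [15, §19] in characteristic zero is of size $d/2$. In the other direction, the stable rank is at most $\max(2,d)$ when $k$ is algebraic over a finite field [15, §17]. For the equality $\operatorname{sr}(\mathbb Z[x])=3$ see [2], [3].

In this work we solve the problem for all fields of dimension at least two, and for a large class of local rings of coefficients.

### *Detailed description of this work*

Suppose that a row $(a_0,a)$ is stable, where $a=(a_1,\dots,a_n)$ has finitely many zeros. A linear homotopy from $a$ to a unimodular row moves these zeros along curves, which must leave the affine variety without meeting $a_0=0$. We apply a reciprocity law on these curves to a function $g$ whose zeros lie in $a_0=0$.

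If $g$ were equal to $1$ everywhere at infinity, this would be the classical argument with a modulus of M. Rosenlicht and J.-P. Serre [10]. In dimension at least two, however, the zeros and poles of $g$ meet the boundary. We therefore take the denominator of $g$ to be an iterated norm form for an extension $L/K$. The uncontrolled points then have residue fields containing $L$, and their contributions vanish modulo norms. Such forms exist in any number of variables, so the argument works in every dimension.

Iterated norm forms come from S. Lang's work on $C_i$ fields [6]. N. Mohan Kumar [8] used hypersurfaces of this kind to construct affine varieties with non-trivial zero-cycles and non-free stably free modules. His construction is the closest antecedent of ours.

### *Main results*

Following K. Kato and T. Kuzumaki [5], a field $k$ has *dimension at most one* if $\operatorname{Br}(k')=0$ for all finite $k'/k$ and, in characteristic $p>0$, also $[k:k^p]\le p$. Otherwise it has *dimension at least two*.

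**Theorem** (see Theorem 2.2.1 and Corollary 2.2.2). *Let $k$ be a field and $d\ge1$.*

1. *If $k$ has dimension at least two, then $\operatorname{sr}(k[x_1,\dots,x_d])=d+1$.*
2. *Assume that $k(\sqrt{-1})$ has cohomological dimension at least two. Let $A$ be an affine $k$-algebra of dimension $d$. If $A$ is generically smooth, or if $k$ is perfect, then $\operatorname{sr}(A)=d+1$.*

No finiteness assumption is made on $k$. The first statement applies, for example, to the field of algebraic $p$-adic numbers, to $\mathbb Q^{\mathrm{ab}}(t)$, to $\overline{\mathbb Q}(s,t)$ and to the separable closure of $\mathbb F_p(s,t)$.

A local ring has stable rank one. Nevertheless, its whole dimension can reappear after adjoining a single variable.

**Theorem** (see Corollary 3.2.2). *Let $R$ be a Noetherian local ring of dimension $e\ge1$ with residue field $\kappa$. Assume that $\kappa$ is finitely generated over its prime field, or that $R$ is regular and $\kappa$ has an extension of prime degree. Then*
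$$\operatorname{sr}(R[x_1,\dots,x_d])=e+d\qquad\text{for all }d\ge1.$$

**Theorem** (see Corollary 3.2.3). *For every non-zero Noetherian ring $R$ of finite dimension $e$ and every $d\ge2$,*
$$e+d-1\le\operatorname{sr}(R[x_1,\dots,x_d])\le e+d+1.$$

We do not settle the problem for every field. For a field of dimension at most one, such as $\overline{\mathbb Q}$, our results in general only place the stable rank in $\{d-1,d,d+1\}$. They exclude $d-1$ unless the field is algebraically closed.

### *Conventions and notations*

1. Rings are commutative with $1$. An affine $k$-algebra is a finitely generated one.
2. If all unimodular rows of length $n+1$ are stable, so are all longer ones [14]. Hence an unstable row of length $n+1$ shows that $\operatorname{sr}(A)\ge n+1$. Also $\operatorname{sr}(A/I)\le\operatorname{sr}(A)$ for every ideal $I$ [14].
3. Ring homomorphisms carry stable rows to stable rows.
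4. For a normalized discrete valuation $v$ we write $\mathcal O_v$ for its ring and $\kappa(v)$ for its residue field. The tame symbol is
$$\partial_v\{g,f\}=(-1)^{v(g)v(f)}\,\overline{g^{v(f)}f^{-v(g)}}\in\kappa(v)^\times .$$
It equals $1$ if either entry is congruent to $1$ at $v$.
5. For a system of parameters $t$ of a Noetherian local ring $R$, we denote its multiplicity by $\operatorname{e}(t;R)$.

## 1. Norms and forms

### 1.1. Fields of dimension at least two

**1.1.1. Definition.** A *norm defect* over $k$ is a triple $(K,L,u)$, where $K/k$ is finite, $L/K$ is normal of prime degree, and $u\in K^\times$ is not a norm from $L$. The extension $L/K$ is thus cyclic or purely inseparable.

**1.1.2. Lemma.** *A field has a norm defect if and only if it has dimension at least two. This is the case if its cohomological dimension is at least two.*

*Proof.* In characteristic $p$, the norms from an extension $K(a^{1/p})$ of degree $p$ form the subfield $K^p(a)$. This is all of $K$ if and only if $[K:K^p]=p$. Since $[K:K^p]=[k:k^p]$, an inseparable norm defect exists exactly when $[k:k^p]>p$.

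A cyclic norm defect gives a non-split cyclic algebra over $K$. Conversely, assume that there is no cyclic norm defect. Let $k'/k$ be finite and $E/k'$ finite Galois, and let $K_\ell$ be the fixed field of an $\ell$-Sylow subgroup. Then $E/K_\ell$ is a tower of cyclic extensions of degree $\ell$, so its norm is surjective. Hence $k'^\times/N_{E/k'}E^\times$ is killed by $[K_\ell:k']$ for every $\ell$, and is trivial. By [11, II, §3.1, Prop. 5] all the groups $\operatorname{Br}(k')$ vanish and $\operatorname{cd}(k)\le1$. ∎

**1.1.3. Lemma.** *If $k$ is not algebraically closed, then $k(x)$ has dimension at least two.*

*Proof.* There are a finite extension $K/k$ and a normal extension $L/K$ of prime degree $\ell$. Every norm from $L(x)$ to $K(x)$ has valuation at infinity divisible by $\ell$. Thus $(K(x),L(x),x)$ is a norm defect. ∎

### 1.2. Iterated norm forms

The following construction is that of [6].

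**1.2.1. Lemma.** *Let $L/K$ have prime degree $\ell$, and let $r\ge1$. There are forms $\Phi$ over $K$ in $r$ variables, of arbitrarily large degree, with $\Phi(1,0,\dots,0)=1$, which are anisotropic over every field $M\supset K$ for which $M\otimes_KL$ is a field.*

*Proof.* Let $\varphi_1$ be the norm form of $L/K$ in a basis starting with $1$. It is anisotropic over every such $M$. Define
$$\varphi_{j+1}=\varphi_1(\varphi_j,\dots,\varphi_j),$$
using $\ell$ disjoint sets of variables. By induction $\varphi_j$ is anisotropic over $M$, of degree $\ell^j$ in $\ell^j$ variables. Take $j$ large and set all but the first $r$ variables equal to zero. ∎

**1.2.2. Remark.** The algebra $M\otimes_KL$ is a field if $M/K$ is finite of degree prime to $\ell$. If $L/K$ is normal, it is a field unless $L$ embeds in $M$ over $K$.

## 2. Affine algebras over fields

### 2.1. Tame symbols along a homotopy

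**2.1.1.** Let $B$ be a ring and $A$ a $B$-algebra generated by $y_1,\dots,y_r$. Let $\Phi$ be a form over $B$ in $r+1$ variables, and let $G$ be a polynomial over $B$ in $r$ variables with $\deg G<\deg\Phi$. Put
$$F_0=\Phi(1,y_1,\dots,y_r),\qquad F_1=F_0+G(y_1,\dots,y_r).$$
Let $a,a'\in A^n$ be rows such that $(F_1,a)$ and $a'$ are unimodular and $a'\equiv a \pmod{F_1}$. Put
$$h=(1-\tau)a+\tau a'\in A[\tau]^n .$$
Let $\mathcal K$ be a field with a homomorphism $A[\tau]/(h)\to\mathcal K$ under which $F_0$, $F_1$, $\tau$ and $\tau-1$ are non-zero. In $\mathcal K^\times$ we set
$$g=F_1/F_0,\qquad f=\tau/(\tau-1).$$

**2.1.2. Lemma.** *Let $v$ be a discrete valuation of $\mathcal K$ which is non-negative on $B$, and assume that $\Phi$ is anisotropic over $\kappa(v)$. Then $\partial_v\{g,f\}=1$, unless $v$ is non-negative on $A[\tau]$ with centre containing $(a,\tau)$. In the latter case $F_0$ and $F_1$ are units at $v$, and*
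$$\partial_v\{g,f\}=\bar g^{\,v(\tau)}.$$

*Proof.* Let $m=\min(0,v(y_1),\dots,v(y_r))$. Anisotropy gives $v(F_0)=m\deg\Phi$.

If $m<0$, then $v(G(y))\ge m(\deg\Phi-1)>v(F_0)$. So $g\equiv1$ at $v$ and the symbol is trivial. If $v(\tau)<0$, then $f\equiv1$ and the symbol is again trivial.

In the remaining case $A[\tau]$ maps to $\mathcal O_v$ and $F_0$ is a unit. If $F_1$ vanished in $\kappa(v)$, then $a=h=0$ in $\kappa(v)^n$, contradicting the unimodularity of $(F_1,a)$. If $\tau-1$ vanished, then $a'=h=0$, which is also impossible. Hence $g$ is a unit and $v(f)=v(\tau)$, which gives the formula. Finally, $v(\tau)>0$ forces $a=h=0$ in $\kappa(v)^n$. ∎

### 2.2. The stable rank

**2.2.1. Theorem.** *Let $A$ be an affine $k$-algebra of dimension $d\ge1$, and let $(K,L,u)$ be a norm defect over $k$. Assume that $A$ is smooth over $k$ at a maximal ideal $\mathfrak m$ of height $d$, and that $A/\mathfrak m$ is separable over $k$ and embeds in $K$ over $k$. Then $\operatorname{sr}(A)=d+1$.*

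*Proof.* By Bass's theorem it suffices to find an unstable unimodular row of length $d+1$.

*Construction of the row.* Choose $a_1,\dots,a_d\in\mathfrak m$ lifting a basis of $\mathfrak m/\mathfrak m^2$. By prime avoidance we may change each $a_i$ modulo $\mathfrak m^2$ so that it lies in no non-maximal minimal prime of $(a_1,\dots,a_{i-1})$. Then $a=(a_1,\dots,a_d)$ has finitely many zeros.

Let $Z$ be the set of zeros of $a$ in $\operatorname{Spec}A_K$. The embedding $A/\mathfrak m\to K$ gives a smooth $K$-point $P\in Z$. By separability, $a$ generates the maximal ideal of the local ring at $P$.

Choose generators $y_1,\dots,y_r$ of $A_K$. There is an $n_0$ such that the polynomials of degree at most $n_0$ in the $y_i$ map onto $\prod_{Q\in Z}\kappa(Q)$. Take a form $\Phi$ in $r+1$ variables as in Lemma 1.2.1, of degree greater than $n_0$, and put $F_0=\Phi(1,y)$. Since $P$ is $K$-rational, $F_0(P)\neq0$. We can choose $G$ of degree at most $n_0$ so that $F_1=F_0+G(y)$ satisfies

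- $F_1(P)=uF_0(P)$;
- $F_1(Q)=F_0(Q)$ for $Q\in Z\setminus\{P\}$ with $F_0(Q)\ne0$;
- $F_1(Q)=1$ for the other $Q\in Z$.

Let $a_0=N_{A_K/A}(F_1)$. As $F_1$ is invertible modulo $a$, so is $a_0$. Thus $(a_0,a)$ is unimodular over $A$. By the Cayley–Hamilton theorem, $F_1$ divides $a_0$ in $A_K$.

*The row is not stable.* Suppose that $a'\equiv a\pmod{a_0}$ is unimodular. We are then in the situation of 2.1.1 for the $K$-algebra $A_K$.

The local ring of $A_K[\tau]$ at $(P,0)$ is regular of dimension $d+1$, with maximal ideal $(a,\tau)=(h,\tau)$. Its quotient by $(h)$ is therefore a discrete valuation ring $\mathcal O_{v_0}$, with uniformizer $\tau$ and residue field $K$. Its fraction field $\mathcal K$ is a function field in one variable over $K$. Weil's reciprocity law gives
$$\prod_v N_{\kappa(v)/K}\,\partial_v\{g,f\}=1,$$
where $v$ runs over the places of $\mathcal K/K$.

If $L$ embeds in $\kappa(v)$ over $K$, the factor at $v$ is a norm from $L$. Otherwise Lemma 2.1.2 applies, by Remark 1.2.2. The factor is then trivial unless $v$ is centred at a point $(Q,0)$ with $Q\in Z$ and $F_0(Q)\neq0$. For $Q\ne P$ it is still trivial, because $g(Q)=1$. The only place centred at $(P,0)$ is $v_0$, and its factor is $g(P)=u$.

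Thus $u$ is a norm from $L$, a contradiction. ∎

**2.2.2. Corollary.** *Let $d\ge1$.*

1. *If $k$ has dimension at least two, then $\operatorname{sr}(k[x_1,\dots,x_d])=d+1$. More precisely, there is an unstable row $(a_0,x_1,\dots,x_d)$ with $a_0(0)=1$.*
2. *Assume $\operatorname{cd}k(\sqrt{-1})\ge2$, and let $A$ be an affine $k$-algebra of dimension $d$. If $A$ is generically smooth or $k$ is perfect, then $\operatorname{sr}(A)=d+1$.*

*Proof.* For (1), use Lemma 1.1.2 and take $a=(x_1,\dots,x_d)$ in the proof above. Then divide $a_0$ by its constant term.

For (2), if $k$ is perfect we may replace $A$ by its reduced quotient. So we may assume that $A$ is generically smooth. It then has a smooth closed point $\mathfrak m$ of height $d$ with separable residue field. Put $k'=(A/\mathfrak m)(\sqrt{-1})$.

The absolute Galois group of $k(\sqrt{-1})$ is torsion-free, so its open subgroups all have the same cohomological dimension [12]. Hence $\operatorname{cd}k'\ge2$, and $k'$ has a norm defect. Theorem 2.2.1 applies. ∎

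**2.2.3. Example.** The row
$$\big((1-3x^2)^2-3(y^2-3z^2)^2+i,\;x,\;y,\;z\big)$$
is not stable over $k[x,y,z]$, for any field $k$ with $\mathbb Q(i)\subset k\subset\mathbb Q_3(i)$. Here $L=k(\sqrt3)$ and $u=1+i$. The element $u$ is not a norm because it is not a square in $\mathbb F_9$.

## 3. Other rings of coefficients

### 3.1. Bounds from residue fields

**3.1.1. Proposition.** *Let $R$ be a non-zero ring, $d\ge1$, and $s=\operatorname{sr}(R[x_1,\dots,x_d])$.*

1. *If the residue field of some prime of $R$ has dimension at least two, then $s\ge d+1$.*
2. *If the residue field of some prime of $R$ is not algebraically closed, then $s\ge d$.*
3. *In all cases $s\ge d-1$.*

*Proof.* For (1) we may pass to a quotient and assume that $R$ is a domain whose fraction field $k$ has dimension at least two. Take the row of Corollary 2.2.2(1). For a suitable $c\in R\setminus\{0\}$, the polynomial $a_0(cx)$ has coefficients in $R$ and constant term $1$. The row $(a_0(cx),x_1,\dots,x_d)$ is unimodular over $R[x]$. It is unstable over $k[x]$, hence over $R[x]$.

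Statement (2) is trivial for $d=1$. For $d\ge2$ it follows from (1) applied to $R[x_1]$, by Lemma 1.1.3. In the same way (3) follows from (2). ∎

**3.1.2. Corollary.** *Let $k$ be algebraic over a finite field and not algebraically closed. Then $\operatorname{sr}(k[x_1,\dots,x_d])=d$ for all $d\ge2$.*

*Proof.* Combine Proposition 3.1.1(2) with the upper bound $\max(2,d)$ of [15, §17]. ∎

### 3.2. Bounds from heights

We use two standard results. The first is the reciprocity law around a point of a surface [4]. If $\mathcal O$ is an excellent normal local domain of dimension two with fraction field $\mathcal K$, then the composite
$$K_2(\mathcal K)\xrightarrow{\ \partial\ }\bigoplus_{\operatorname{ht}v=1}\kappa(v)^\times\xrightarrow{\ \operatorname{ord}\ }\mathbb Z$$
is zero, where $\operatorname{ord}$ is defined by lengths.

The second is the associativity formula for multiplicities [7], [9, §24]. If $(w,t)$ is a system of parameters of a catenary Noetherian local domain $\mathcal O$, with $t$ a single element, then
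$$\operatorname{e}(w,t;\mathcal O)=\sum_{\mathfrak r}\operatorname{e}(w;\mathcal O_{\mathfrak r})\cdot\operatorname{length}\mathcal O/(\mathfrak r,t),$$
where $\mathfrak r$ runs over the minimal primes of $(w)$.

**3.2.1. Theorem.** *Let $R$ be a Noetherian ring and $\mathfrak p$ a prime of height $e\ge1$. Let $t=(t_1,\dots,t_e)$ be a system of parameters of $R_{\mathfrak p}$. Assume that $\kappa=\kappa(\mathfrak p)$ has an extension of prime degree $\ell\nmid\operatorname{e}(t;R_{\mathfrak p})$. Then*
$$\operatorname{sr}(R[x_1,\dots,x_d])\ge e+d\qquad\text{for all }d\ge1.$$

*Proof.* *Step 1: the row.* We may assume that $t_i\in R$. Lemma 1.2.1 gives forms over $\kappa$ in $d+1$ and in $e$ variables which are anisotropic over all finite extensions of degree prime to $\ell$. Clear their denominators by a common factor and lift them to forms $\Phi$ and $\Psi$ over $R$ with
$$\Phi(1,0,\dots,0)=\Psi(1,0,\dots,0)=b\notin\mathfrak p.$$
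Put $T=\Psi(t_1,\dots,t_e)$. In $R[1/T][x]$ put $y_1=x_1-1/T$ and $y_i=x_i$ for $i\ge2$, and set
$$F_0=\Phi(1,y),\qquad F_1=F_0+b(t_1-1).$$
Define
$$a=(t_2,\dots,t_e,\;1-Tx_1,\;x_2,\dots,x_d),$$
$$a_0=\Phi(T,\,Tx_1-1,\,Tx_2,\dots,Tx_d)+b(t_1-1)T^{\deg\Phi}.$$
Thus $a_0\in R[x]$ maps to $T^{\deg\Phi}F_1$.

Since $T\equiv b\,t_1^{\deg\Psi}$ modulo $(t_2,\dots,t_e)$, we have
$$R[x]/(a)=\big(R/(t_2,\dots,t_e)\big)[1/bt_1].$$
In this ring $F_0=b$ and $F_1=bt_1$. So $(a_0,a)$ is a unimodular row of length $e+d$. Suppose that it is stable, and let $a'\equiv a\pmod{a_0}$ be unimodular.

*Step 2: multiplicities.* By additivity of multiplicities, the completion of $R_{\mathfrak p}$ has a quotient domain $S$ of dimension $e$ with $\ell\nmid\operatorname{e}(t;S)$. Put $B=S[1/T]$ and $A=B[y_1,\dots,y_d]$, and define $h$ as in 2.1.1.

Let $\mathfrak p_j$ be the minimal primes of $(t_2,\dots,t_e)S$. Each has height $e-1$, and $\dim S/\mathfrak p_j=1$. The primes of $A[\tau]$ containing $(a,\tau)=(h,\tau)$ are the maximal ideals $\mathfrak n_j=(\mathfrak p_j,y,\tau)$. Let $\mathcal O_j$ be the local ring at $\mathfrak n_j$. It is a localization of a polynomial ring over $S_{\mathfrak p_j}$. So $(h,\tau)$ is a system of parameters of $\mathcal O_j$, of multiplicity $\operatorname{e}(t_2,\dots,t_e;S_{\mathfrak p_j})$.

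Let $\mathfrak r$ run over the minimal primes of $(h)$ which are contained in some $\mathfrak n_j$. Put
$$I(\mathfrak r)=\sum_j\operatorname{length}\mathcal O_j/(\mathfrak r,\tau)\cdot\operatorname{length}S/(\mathfrak p_j,t_1).$$
Applying the associativity formula to each $\mathcal O_j$ and then to $S$, we get
$$\sum_{\mathfrak r}\operatorname{e}(h;A[\tau]_{\mathfrak r})\,I(\mathfrak r)=\operatorname{e}(t;S).$$
We will reach a contradiction by showing that $\ell$ divides every $I(\mathfrak r)$.

*Step 3: reciprocity.* Fix $\mathfrak r$ and let $\mathcal K$ be its residue field. Let $\Gamma$ be the normalization of the closure of $V(\mathfrak r)$ in $\mathbb P^{d+1}_S$, taken in the affine coordinates $x_1,\dots,x_d,\tau$. It is excellent and proper over $S$.

If $\mathfrak r\subset\mathfrak n_j$, then $\dim\mathcal O_j/\mathfrak r=1$, and the residue field of $\mathfrak n_j$ is the fraction field of $S/\mathfrak p_j$. By the dimension formula, $\Gamma$ therefore has dimension two at all its closed points.

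For a point $v\in\Gamma$ of codimension one, define
$$\deg_v:\kappa(v)^\times\to\mathbb Z,\qquad w\mapsto\sum_z[\kappa(z):\kappa]\operatorname{ord}_z(w),$$
where $z$ runs over the closed points of the normalization of $\overline{\{v\}}$. Sum the reciprocity laws at the closed points of $\Gamma$, weighted by their residue degrees over $\kappa$. This gives
$$\sum_v\deg_v\partial_v\{g,f\}=0.\tag{$*$}$$

If $v$ lies over the closed point of $\operatorname{Spec}S$, its closure is a proper curve over $\kappa$, and $\deg_v=0$.

Otherwise the normalization of $\overline{\{v\}}$ is the spectrum of a complete discrete valuation ring finite over $S$. Let $z$ be its closed point. If $\ell$ divides $[\kappa(z):\kappa]$, then $\deg_v\equiv0\pmod\ell$. If not, $\Phi$ and $\Psi$ are anisotropic over $\kappa(z)$, hence over $\kappa(v)$. The $t_i$ do not all vanish at $v$, so $T$ is a unit at $v$, and Lemma 2.1.2 applies.

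Thus, modulo $\ell$, only the valuations centred at some $\mathfrak n_j$ contribute to $(*)$. At such a valuation $\bar g=t_1$, so
$$\deg_v\partial_v\{g,f\}=v(\tau)\,[\kappa(v):\kappa(\mathfrak n_j)]\cdot\operatorname{length}S/(\mathfrak p_j,t_1).$$
For fixed $j$, the sum of $v(\tau)[\kappa(v):\kappa(\mathfrak n_j)]$ over the valuations centred at $\mathfrak n_j$ is $\operatorname{length}\mathcal O_j/(\mathfrak r,\tau)$. Hence $(*)$ gives $I(\mathfrak r)\equiv0\pmod\ell$, as required. ∎

**3.2.2. Corollary.** *Let $R$ be a Noetherian local ring of dimension $e\ge1$. Assume that its residue field has an extension of prime degree not dividing the multiplicity of some system of parameters. Then*
$$\operatorname{sr}(R[x_1,\dots,x_d])=e+d\qquad\text{for all }d\ge1.$$
*The hypothesis holds if the residue field is finitely generated over its prime field. It also holds if $R$ is regular and the residue field has an extension of prime degree.*

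*Proof.* The lower bound is Theorem 3.2.1.

For the upper bound we use Bass's theorem in the following form [1, Ch. V, §3]. If the maximal spectrum of a Noetherian ring is a finite union of subspaces of dimension at most $n$, then the stable rank is at most $n+1$. Let $t_1$ be part of a system of parameters of $R$. Both $(R/t_1)[x]$ and $R[1/t_1][x]$ have dimension at most $e+d-1$, and their spectra cover that of $R[x]$. Hence $\operatorname{sr}(R[x])\le e+d$.

A finitely generated field is finite or carries a discrete valuation, so it has extensions of every degree. A regular system of parameters has multiplicity one. This proves the last two assertions. ∎

**3.2.3. Corollary.** *Let $R$ be a non-zero Noetherian ring of finite dimension $e$, and let $d\ge2$. Then*
$$e+d-1\le\operatorname{sr}(R[x_1,\dots,x_d])\le e+d+1.$$

*Proof.* The upper bound is Bass's. For $e=0$ the lower bound is Proposition 3.1.1(3).

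For $e\ge1$, let $\mathfrak p$ be a prime of height $e$. The prime $\mathfrak pR[x_1]$ also has height $e$, and its residue field $\kappa(\mathfrak p)(x_1)$ has extensions of every degree. Apply Theorem 3.2.1 to $R[x_1]$ and the remaining $d-1$ variables. ∎

## References

1. H. Bass, *Algebraic K-theory*, Benjamin, 1968.
2. F. Grunewald, J. Mennicke, L. Vaserstein, On the groups $SL_2(\mathbb Z[x])$ and $SL_2(k[x,y])$, *Israel J. Math.* 86 (1994).
3. L. Guyot, The stable rank of $\mathbb Z[x]$ is 3, arXiv:2111.02965.
4. K. Kato, Milnor K-theory and the Chow group of zero cycles, *Contemp. Math.* 55 (1986).
5. K. Kato, T. Kuzumaki, The dimension of fields and algebraic K-theory, *J. Number Theory* 24 (1986).
6. S. Lang, On quasi algebraic closure, *Ann. of Math.* 55 (1952).
7. C. Lech, On the associativity formula for multiplicities, *Ark. Mat.* 3 (1957).
8. N. Mohan Kumar, Stably free modules, *Amer. J. Math.* 107 (1985).
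9. M. Nagata, *Local rings*, Interscience, 1962.
10. J.-P. Serre, *Groupes algébriques et corps de classes*, Hermann, 1959.
11. J.-P. Serre, *Galois cohomology*, Springer, 1997.
12. J.-P. Serre, Sur la dimension cohomologique des groupes profinis, *Topology* 3 (1965).
13. A. Suslin, Mennicke symbols and their applications in the K-theory of fields, *Lecture Notes in Math.* 966, Springer, 1982.
14. L. Vaserstein, Stable rank of rings and dimensionality of topological spaces, *Funct. Anal. Appl.* 5 (1971).
15. L. Vaserstein, A. Suslin, Serre's problem on projective modules over polynomial rings, and algebraic K-theory, *Math. USSR Izv.* 10 (1976).
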